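\documentclass{amsart}

\usepackage{amssymb, amsmath, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\mm}{\mathfrak m}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inte}{int}
\numberwithin{equation}{section}

\begin{document}

\title[Generic maps with bounded one-dimensional fibers]{Generic maps with one-dimensional fibers of bounded topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The fibers of a generic smooth map from a closed $n$-manifold to an $(n-1)$-manifold are graphs. The singularities of such maps are known to reflect the complexity of the source, and it is natural to ask whether a single fiber must reflect it too. We prove that it need not. Every closed connected $n$-manifold admits an open set of maps to $\R^{n-1}$ whose fibers all have at most $\exp(O(\sqrt n))$ components. The same holds in every $\pi_1$-surjective homotopy class of maps to a closed $(n-1)$-manifold. For stably parallelizable manifolds and Euclidean target, $20n+1$ components suffice. In general, the order $\sqrt n$ of the exponent is optimal.
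\end{abstract}

\maketitle

\section{Introduction}
A smooth map $f:X\to N$ cuts the manifold $X$ into fibers, and one may try to understand $X$ by choosing $f$ so that the fibers are simple. For real-valued functions this is the viewpoint of Morse theory. For vector-valued functions it leads to the \emph{Stein factorization}, or \emph{Reeb space}, whose points are the connected components of the fibers \cite{Sa}.

In \cite{Gr1,Gr2} Gromov took up the problem of estimating the least possible topology of the fibers of a generic map. He showed that there are manifolds of a fixed dimension on which every generic function has a level set with Betti numbers as large as desired. He also obtained homological lower bounds for maps with higher-dimensional targets, some of which were later made sharp by Alagalingam \cite{Al}.

The first case with fibers of positive dimension is $\dim X=n$ and $\dim N=n-1$. Here a regular fiber is a union of circles, so its topology is just its number of components. The map as a whole cannot be kept simple: already for $n=3$, the number of double points of its set of critical values is bounded below by a multiple of the simplicial volume \cite{CT,Gr1}. This says nothing about any single fiber, and leaves the following question. Does every closed $n$-manifold admit a generic map to $\R^{n-1}$ whose fibers have a number of components bounded in terms of $n$ alone?

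The closest results known to us are these:
\begin{itemize}
\item Walsh \cite{Wa} deforms $\pi_1$-surjective maps to continuous maps with connected fibers, but connectedness need not survive a perturbation;
\item Gay and Kirby \cite{GK} obtain connected fibers for generic maps to surfaces when the fibers have dimension at least two;
\item Kalm\'ar and Stipsicz \cite{KS} bound the number of components for stable maps from $3$-manifolds to the plane in terms of a surgery diagram.
\end{itemize}
For $n=2$ the answer is elementary, and for $n=3$ open books offer another approach. We know of no earlier bound, independent of the manifold, for any $n\ge4$.

Our main result answers the question affirmatively in every dimension (Bounded Fiber Theorem~\ref{main}). Every closed connected $n$-manifold has a non-empty open set of maps to $\R^{n-1}$ all of whose fibers have at most $6^{(1+o(1))\sqrt n}$ components. The same is true in any $\pi_1$-surjective homotopy class of maps to a closed $(n-1)$-manifold. It follows that finitely many graphs suffice as the fibers of suitable generic maps of all closed connected $n$-manifolds (Corollary~\ref{graphs}).

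The proof joins almost all the circles of a fiber to a single extra circle. Connecting fibers by fiberwise $1$-handles is a familiar device \cite{EGM,GK}, but with one-dimensional fibers it presents two difficulties. The handles change the source manifold, and a second handle between the same two circles may separate them again. We attach the handles along one long disc that is transverse to the fibers and meets almost every circle exactly once. The operation is then a connected sum with a sphere. The exceptional circles lie near a set of codimension one, and general position leaves few of them in each fiber.

We also show that the growth of the bound cannot be avoided: some $n$-manifolds require $\exp(\sqrt n/512-O(1))$ components (Theorem~\ref{lower}). Forcing large fibers by characteristic classes is a classical idea; see Karasev \cite{Ka} for multiple points of maps. We combine it with an average count of real solutions of quadratic systems, in the spirit of \cite{EK,LS}.

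{\em Outline.} Section~\ref{background} fixes the definitions and states the results that we quote. Section~\ref{local} bounds the number of components that a singular point can produce. The Bounded Fiber Theorem is proved in Section~\ref{bounded}, and the lower bound in Section~\ref{growth}. Some remaining questions are collected in Section~\ref{discussion}.

\section{Background on generic maps}\label{background}
Throughout, $X$ is a closed connected smooth manifold of dimension $n\ge3$, and $m=n-1$. The target $N$ is either $\R^m$ or a closed connected smooth $m$-manifold, and carries a Riemannian metric. The space $C^\infty(X,N)$ has the $C^\infty$ topology. A property is \emph{generic} if it holds on a residual, hence dense, subset.

The \emph{corank} of $f$ at $x$ is $m-\operatorname{rank}df_x$. Points of positive corank are \emph{singular}, and they form a closed set $\Sigma(f)$. A component of a fiber that contains no singular point is a smooth circle, and we call it a \emph{regular circle}.

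A constant map has connected fibers, so our question is only meaningful for bounds that survive perturbations.

\begin{defi}[Component number]
The \emph{component number} $b(f)$ is the least $K$ such that all fibers of all maps in some neighborhood of $f$ have at most $K$ components, or $\infty$ if there is no such $K$. We set
$$c(X)=\min_{f:X\to\R^m}b(f),\qquad c(n)=\sup_{\dim X=n}c(X).$$
\end{defi}

Thus every dense class of maps contains one whose fibers have at most $c(X)$ components. This applies, for example, to the topologically stable maps \cite{GWPL}.

The \emph{multiplicity} at $x$ of a smooth germ $G:(\R^n,x)\to\R^n$ is the dimension of the quotient of the ring $\mathcal E$ of smooth function germs at $x$ by the ideal generated by the components of $G-G(x)$. We write $\mm$ for the maximal ideal of $\mathcal E$.

\begin{defi}[Order of a singular point]\label{order}
A singular point $x$ of $f$ has \emph{order at most $\mu$} if, in some local coordinates, there is a function $h$ with $h(x)=0$ such that both $(f,h)$ and $(f,J)$ have multiplicity at most $\mu$ at $x$, where $J=\det d(f,h)$.
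\end{defi}

A \emph{fold point} is one where $f$ has the local form $(u,v_0,v_1)\mapsto(u,v_1^2\pm v_0^2)$. Taking $h=v_0$ shows that it has order at most $2$. A \emph{fold map} is a map with no other singular points. Fold maps form an open set.

\begin{defi}
A map $f:X\to N$ is \emph{$\mu$-tame} if $\Sigma(f)$ is a finite union of submanifolds of codimension at least $2$, and each fiber contains at most $m$ singular points, all of order at most $\mu$.
\end{defi}

We use the following known results. The first follows from the multijet transversality theorem \cite{GG}.

\begin{prop}[Transversality]\label{transv}
For a generic $f:X\to N$, the points of corank $r$ form a submanifold of codimension $r(r+1)$, and no fiber contains more than $m$ singular points.
\end{prop}

\begin{prop}[Walsh \cite{Wa}]\label{walsh}
If $N$ is closed, every continuous map $X\to N$ that is surjective on fundamental groups is homotopic to a continuous surjection with connected fibers.
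\end{prop}

\begin{prop}[Eliashberg \cite{El}; see also \cite{An}]\label{folds}
If $X$ is stably parallelizable, there is a fold map $X\to\R^m$.
\end{prop}

\begin{prop}[Thom--Porteous \cite{Po}]\label{porteous}
If a smooth map $X\to\R^m$ has corank less than $R$ everywhere, then the Stiefel--Whitney classes of $X$ satisfy $\det(w_{R+1+j-i})_{1\le i,j\le R}=0$.
\end{prop}

\begin{prop}[Expected number of zeros {\cite[Section 7]{EK}}]\label{kacrice}
Let $P:\R^r\to\R^r$ be polynomial, let $\varphi(v)=(1,v,P(v))$, and let $M$ be an $r\times(2r+1)$ matrix with independent standard Gaussian entries. The expected number of real solutions of $M\varphi(v)=0$ is
$$\frac1{\sigma_r}\int_{\R^r}\frac{\sqrt{\gamma(v)}}{|\varphi(v)|^{r+1}}\,dv,\qquad\sigma_r=\int_{\R^r}\frac{dv}{(1+|v|^2)^{(r+1)/2}},$$
where $\gamma$ is the Gram determinant of $\varphi,\partial_1\varphi,\dots,\partial_r\varphi$.
\end{prop}

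\section{Singular points and components of fibers}\label{local}
Small circles are born at singular points, and the construction of Section~\ref{bounded} cannot reach all of them. Here we show that a singular point of order at most $\mu$ accounts for at most $3\mu$ components of a nearby fiber (Proposition~\ref{nearby}). We then bound the order of the singular points of a generic map (Proposition~\ref{generic}).

\subsection{Components near a singular fiber}
We start with the smooth version of the fact that algebraic multiplicity bounds geometric multiplicity (cf.\ \cite[Section 5]{AGV}).

\begin{lem}\label{preimages}
Let $G:(\R^n,0)\to(\R^n,0)$ have multiplicity at most $\mu$. There is $\delta>0$ such that every smooth map within $\delta$ of $G$ in the $C^\mu$ norm on the closed ball of radius $\delta$ takes each value at most $\mu$ times on that ball.
\end{lem}
\begin{proof}
Otherwise, for all large $j$ there is a map $G_j$, within $1/j$ of $G$ on the ball of radius $1/j$, that takes a value $z_j$ at $\mu+1$ distinct points $p_0,\dots,p_\mu$ of that ball. Note that $z_j\to0$. Let $\mathcal P$ be the space of polynomials of degree at most $\mu$. Those vanishing at these points form a subspace $V_j$ of codimension $\mu+1$. Passing to a subsequence, we may assume that $V_j$ converges to a subspace $V$ of the same codimension.

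A smooth function $\psi$ agrees at $p_0,\dots,p_\mu$ with its Kergin interpolant \cite{MM},
$$K_j\psi(x)=\sum_{k=0}^{\mu}\int_{\Delta^k}d^k\psi(t_0p_0+\dots+t_kp_k)(x-p_0,\dots,x-p_{k-1})\,dt,$$
where the simplex $\Delta^k$ has volume $1/k!$. Let $a$ be a smooth germ with values in $\R^n$. Then $K_j\langle a,G_j-z_j\rangle$ belongs to $V_j$, and by the formula it converges to the Taylor polynomial of $\langle a,G\rangle$. Hence $V$ contains the Taylor polynomials of all elements of the ideal of $G$. These form a subspace of $\mathcal P$ of codimension at most $\mu$, a contradiction.
\end{proof}

\begin{prop}[Nearby fibers]\label{nearby}
Suppose that $f^{-1}(y)$ contains only finitely many singular points $x_1,\dots,x_s$, of orders at most $\mu_1,\dots,\mu_s$, and set $S=\sum\mu_j$. Then:
\begin{enumerate}
\item[$(i)$] $f^{-1}(y)$ is the disjoint union of a finite number $a$ of regular circles and of a graph with vertices $x_j$ of valence at most $2\mu_j$;
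\item[$(ii)$] for $(g,z)$ close to $(f,y)$, the fiber $g^{-1}(z)$ has at most $a+3S$ components;
\item[$(iii)$] if $U$ is a neighborhood of the union of the regular circles of $f^{-1}(y)$, then for $(g,z)$ close to $(f,y)$ all but at most $3S$ components of $g^{-1}(z)$ lie in $U$.
\end{enumerate}
\end{prop}
\begin{proof}
At $x_j$ take $h$ and $J$ as in Definition~\ref{order}. Choose a closed coordinate ball $O_j$ about $x_j$ so small that Lemma~\ref{preimages} applies on it to $(f,h)$ and $(f,J)$. We may also assume that $x_j$ is the only point of $f^{-1}(y)\cap O_j$ where $h$ or $J$ vanishes. Set $A_j=O_j\cap\{|h|\le\eps\}$, with $\eps$ so small that $f^{-1}(y)$ misses $A_j\cap\partial O_j$.

On $f^{-1}(y)\cap A_j\setminus\{x_j\}$ the function $h$ is a proper local homeomorphism to $[-\eps,\eps]\setminus\{0\}$, with at most $\mu_j$ points over each value. So $f^{-1}(y)\cap A_j$ consists of $x_j$ and at most $2\mu_j$ arcs ending there. The rest of the fiber is covered by finitely many arcs of regular points. This proves $(i)$.

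For $(g,z)$ close to $(f,y)$, the fiber $g^{-1}(z)$ also misses $A_j\cap\partial O_j$. Hence a component that meets $A_j$ either contains a point of $O_j$ with $h=\pm\eps$, or lies in the interior of $A_j$. In the second case $\det d(g,h)$ vanishes at a maximum point of $h$ on that component. By Lemma~\ref{preimages} there are at most $2\mu_j$ components of the first kind and $\mu_j$ of the second.

Now let $(g_k,z_k)\to(f,y)$, and let $\Gamma_k$ be a component of $g_k^{-1}(z_k)$ that misses all the $A_j$. A subsequence converges in the Hausdorff metric to a compact connected set $\Gamma\subseteq f^{-1}(y)$ of regular points. Each point of $\Gamma$ has a neighborhood that $g_k^{-1}(z_k)$ meets in a single arc for large $k$. These arcs belong to $\Gamma_k$ and converge to an arc of $f^{-1}(y)$ through the point. Therefore $\Gamma$ is open in $f^{-1}(y)$, so it is a regular circle. For the same reason, two sequences of distinct components cannot converge to the same circle. Statements $(ii)$ and $(iii)$ follow.
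\end{proof}

By compactness of $X$, statement $(ii)$ gives the following criterion.

\begin{cor}\label{criterion}
Suppose that each fiber of $F:X\to N$ has at most $A$ components, and finitely many singular points whose orders add up to at most $S$. Then $b(F)\le A+3S$.
\end{cor}

\subsection{The order of a generic singular point}
That generic singular points have bounded order is a consequence of Tougeron's theory of finite determinacy \cite{To,GWPL}. We need a quantitative form of this fact. Set
$$\nu=n+1,\qquad s_0=\lfloor(2\nu)^{1/3}\rfloor,\qquad\mu_n=\lfloor\sqrt n\rfloor\,6^{\lfloor\sqrt n\rfloor}(2\nu)^{s_0+1}.$$
Note that $\mu_n=6^{(1+o(1))\sqrt n}$.

Fix $1\le r\le\sqrt n$, and let $s=\min\{r,s_0\}$. For a map $g=(g_1,\dots,g_r)$ of the variables $v_0,\dots,v_r$, write $J_g=\det(\partial g_i/\partial v_j)_{1\le i,j\le r}$. Let $\Lambda$ be the space of polynomial maps $g:\C^{r+1}\to\C^r$ with $g(0)=0$ whose first $r-s$ components have degree at most $6$ and whose last $s$ components have degree at most $2\nu$. We write $g=(g',g'')$ and $\Lambda=\Lambda'\times\Lambda''$ accordingly.

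\begin{lem}\label{codim1}
The maps $g\in\Lambda$ that have infinitely many common zeros with $J_g$ form a constructible set of codimension at least $\nu$.
\end{lem}
\begin{proof}
Call distinct non-zero points $p_1,\dots,p_k$ \emph{$e$-independent} if for each $i$ some polynomial $\ell_i$ of degree at most $e$ equals $1$ at $p_i$ and $0$ at the other points. In that case a polynomial of degree at most $2e+2$ vanishing at $0$ can be given arbitrary $1$-jets at these points. Indeed, it suffices to add up products of $\ell_i^2$, a linear form not vanishing at $p_i$, and an affine function. Any $\nu$ distinct non-zero points are $(\nu-1)$-independent.

Given $g'$, let $V=\{p\ne0:g'(p)=0\}$. Let $V_0\subseteq V$ be the set where the $(r-s)\times r$ matrix $(\partial g'_i/\partial v_j)_{j\ge1}$ has rank less than $r-s$. This set is empty if $s=r$.

Assume $s<r$, and set $k=\binom{s+3}2$. Consider the pairs formed by $g'\in\Lambda'$ and a $2$-independent $k$-tuple of points of its $V_0$. Each point moves in $\C^{r+1}$ and imposes $(r-s)+(s+1)=r+1$ conditions on $g'$, independently of the other points. So the set of pairs has dimension at most $\dim\Lambda'$.

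If $V_0$ has an irreducible component of dimension at least $s+1$, then $s+1$ coordinates are algebraically independent on it. The polynomials of degree at most $2$ therefore restrict to a space of dimension at least $k$, and a generic $k$-tuple of points of that component is $2$-independent. The pairs over such a $g'$ form a set of dimension at least $k(s+1)\ge(s+1)^3/2\ge\nu$. Hence these $g'$ have codimension at least $\nu$ in $\Lambda'$.

Now fix $g'$ with $\dim V_0\le s$. The set $V\setminus V_0$ is empty or smooth of dimension $s+1$. Being a common zero of $g$ and $J_g$ imposes $s$ conditions on the $1$-jet of $g''$ at a point of $V_0$, and $s+1$ conditions at a point of $V\setminus V_0$. So the pairs formed by $g''$ and $\nu$ distinct non-zero common zeros make up a set of dimension at most $\dim\Lambda''$. If there are infinitely many common zeros, they contain a curve, and the pairs over $g''$ form a set of dimension at least $\nu$. Hence these $g''$ have codimension at least $\nu$ in $\Lambda''$, and the claim follows.
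\end{proof}

\begin{lem}\label{codim2}
Let $\mu=\mu_n$. In the space of $(\mu+1)$-jets of germs $g:(\R^{r+1},0)\to(\R^r,0)$ there is an algebraic set $Z$ of codimension at least $\nu$ with the following property. If the jet of $g$ is not in $Z$, then both ideals $(g,v_0)$ and $(g,J_g)$ have codimension at most $\mu$ in $\mathcal E$.
\end{lem}
\begin{proof}
Define $Z$ by the condition that $\dim\mathcal E/(I+\mm^{\mu+1})>\mu$ for at least one of the two ideals $I$. Outside $Z$, Nakayama's lemma gives $\mm^\mu\subseteq I$, which yields the stated property. The condition bounds the rank of matrices with entries polynomial in the jet. So it also defines an algebraic set $Z_\C$ of complex jets, invariant under scalar multiplication, whose real locus is $Z$.

Suppose that $g\in\Lambda$ has finitely many common zeros with $J_g$. Then it has finitely many zeros in the hyperplane $v_0=0$, because $J_g$ vanishes on any curve of such zeros. By B\'ezout's inequality, both ideals have codimension at most $6^{r-s}(2\nu)^s\cdot2\nu r\le\mu$ in the local ring at $0$. Thus $g\notin Z_\C$.

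By Lemma~\ref{codim1}, $Z_\C\cap\Lambda$ has codimension at least $\nu$ in the linear subspace $\Lambda$ of the jet space. Each irreducible component of $Z_\C$ is a cone, so it meets $\Lambda$. Its codimension is therefore at least that of its intersection with $\Lambda$ inside $\Lambda$. Hence $Z_\C$, and with it $Z$, has codimension at least $\nu$.
\end{proof}

\begin{prop}\label{generic}
A generic map $f:X\to N$ is $\mu_n$-tame.
\end{prop}
\begin{proof}
By Proposition~\ref{transv}, it remains to bound the order at points of corank $r\le\sqrt n$. Fix finite atlases of $X$ and $N$. In each pair of charts, consider all ways of splitting the source coordinates as $(u,v)\in\R^{m-r}\times\R^{r+1}$ and the map as $f=(f',f'')$, with $f'$ taking values in $\R^{m-r}$.

At a point $x$ where $\partial f'/\partial u$ is invertible, center $v$ at $x$, solve $f'(u,v)=f'(x)$ as $u=u(v)$, and set $g(v)=f''(u(v),v)-f''(x)$. The jet of $g$ is a smooth function of the jet of $f$. This function is a submersion, since adding to $f''$ a polynomial in $v$ without constant term adds the same polynomial to $g$. By Lemma~\ref{codim2}, the jets of $f$ sent into $Z$ form a finite union of submanifolds of codimension greater than $n$. By Thom's transversality theorem a generic $f$ avoids them, for all $r$ and all splittings.

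At a point of corank $r$ some splitting has $\partial f'/\partial u$ invertible. Take $h=v_0$. On the graph of $u(v)$, the Jacobian of $(f,h)$ equals $J_g$ times a non-vanishing function. So the multiplicities of $(f,h)$ and $(f,J)$ are the codimensions of $(g,v_0)$ and $(g,J_g)$, and both are at most $\mu_n$.
\end{proof}

\section{Maps with bounded fibers}\label{bounded}
Set $C_n=(6\mu_n+17)n$, so that $C_n=6^{(1+o(1))\sqrt n}$. Our main result reads as follows.

\begin{thm}[Bounded Fiber Theorem]\label{main}
Let $X$ be a closed connected smooth manifold of dimension $n\ge3$.
\begin{enumerate}
\item[$(i)$] There is a smooth map $F:X\to\R^{n-1}$ with $b(F)\le C_n$.
\item[$(ii)$] If $X$ is stably parallelizable, there is a fold map $F:X\to\R^{n-1}$ with $b(F)\le20n+1$.
\item[$(iii)$] If $N$ is a closed connected $(n-1)$-manifold, every map $X\to N$ that is surjective on fundamental groups is homotopic to a smooth map $F$ with $b(F)\le C_n$.
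\end{enumerate}
\end{thm}

The three statements come from one construction. Its input is a $\mu$-tame map $f:X\to N$ satisfying the following hypothesis.
\begin{itemize}
\item[(H)] There are a finite cover of $X$ by connected open sets $X_\alpha$ and smoothly embedded closed $m$-balls $B_\alpha\subseteq N$ such that $\overline{f(X_\alpha)}\subseteq\inte B_\alpha$, and each point of $N$ lies in at most $k$ of the balls.
\end{itemize}
For $N=\R^m$ this holds with a single large ball, and the reader may keep that case in mind. We fix $\eps>0$ such that the $\eps$-neighborhood of each $f(X_\alpha)$ lies in $\inte B_\alpha$. A \emph{transverse disc} is a smoothly embedded closed $m$-disc in $X\setminus\Sigma(f)$ that is transverse to the fibers.

\begin{rem}\label{thin}
Let $p$ be a continuous, locally injective map between manifolds. If $p$ is at most $l$-to-one on a compact set, then it is at most $l$-to-one on a neighborhood of that set. Otherwise a sequence of $(l+1)$-tuples of distinct points with a common image would converge to a tuple in the compact set, and local injectivity would keep the limits distinct.
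\end{rem}

We first mark one point on almost every circle.

\begin{prop}\label{discs}
There are finitely many disjoint transverse discs $D_i$ such that:
\begin{enumerate}
\item[$(i)$] $f$ embeds each $D_i$, with image of diameter less than $\eps$;
\item[$(ii)$] $\bigcup D_i$ meets only regular circles, and meets each of them at most once;
\item[$(iii)$] in each fiber, at most $3\mu m+m$ components miss $\bigcup\inte D_i$;
\item[$(iv)$] each fiber contains at most $m$ points of $\bigcup\partial D_i$.
\end{enumerate}
\end{prop}
\begin{proof}
Each regular circle has a neighborhood on which $f$ is a trivial circle bundle over a ball. Hence the set $W$ of all regular circles is a Hausdorff $m$-manifold, their union is a circle bundle over $W$, and $f$ induces a local diffeomorphism $p:W\to N$.

For $y\in f(X)$, take a compact neighborhood in $W$ of the finitely many regular circles over $y$. By Proposition~\ref{nearby}$(iii)$, it contains all but at most $3\mu m$ components of each nearby fiber of $f$. Since $f(X)$ is compact, there is a compact set $W_0\subseteq W$ containing all but at most $3\mu m$ components of every fiber.

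Triangulate $W$ smoothly, and let $L$ be a finite union of $m$-simplices with $W_0\subseteq\inte L$. After subdividing, we may assume that $p$ embeds a neighborhood of each simplex, with image of diameter less than $\eps$. Let $L'$ be the $(m-1)$-skeleton of $L$.

We may also assume that $p$ is at most $m$-to-one on $L'$. Indeed, the $(m+1)$-tuples of points of $L'$ form a set of dimension $m^2-1$, while having a common image is a condition of codimension $m^2$. By multijet transversality, maps arbitrarily close to $p$ are at most $m$-to-one on $L'$. Near $L$ such a map has the form $p\circ\phi$, with $\phi$ an embedding close to the inclusion, and we replace $L$ by $\phi(L)$.

By Remark~\ref{thin}, $p$ is at most $m$-to-one on an open neighborhood $U$ of $L'$. Inside each open $m$-simplex choose a smooth closed disc whose interior contains all points of the simplex outside $U$. Lift these discs to $X$ by sections of the circle bundle. The lifts satisfy $(i)$ and $(ii)$. Properties $(iii)$ and $(iv)$ hold because the points of $L$ outside the open discs lie in $U$.
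\end{proof}

Assign each $D_i$ to an index $\alpha$ such that $D_i$ meets $X_\alpha$, and disregard the indices that receive no disc. Next we join the discs with the same index by thin strips.

\begin{prop}\label{strips}
There are disjoint transverse discs $E_\alpha$ and smooth functions $\theta_\alpha:E_\alpha\to(0,1)$ such that:
\begin{enumerate}
\item[$(i)$] the interior of $E_\alpha$ contains the discs assigned to $\alpha$;
\item[$(ii)$] $(f,\theta_\alpha)$ embeds $E_\alpha$ in $\inte B_\alpha\times(0,1)$;
\item[$(iii)$] each fiber contains at most $m+2$ points of $\bigcup E_\alpha\setminus\bigcup\inte D_i$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $X'_\alpha$ be the union of $X_\alpha$ with small connected open neighborhoods of all the discs that meet $X_\alpha$. This is a connected open set, it is mapped into $\inte B_\alpha$, and each disc is either contained in it or disjoint from it. It remains connected after we remove the discs and the set $\Sigma(f)$, which has codimension at least $2$.

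Extend each $D_i$ to a slightly larger transverse disc $D_i^+$. Order the discs assigned to $\alpha$, and join each to the next by a smooth arc in $X'_\alpha\setminus\Sigma(f)$ that meets $\bigcup D_i$ only at its endpoints. Near an endpoint the arc should lie in $D_i^+$ and be transverse to $\partial D_i$. We choose all endpoints with distinct images in $N$.

Since $f$ is a submersion along the arcs, small perturbations of their images lift to $X$. As $n\ge3$ and $m\ge2$, general position allows us to assume that the arcs are embedded and disjoint, that $f$ immerses them, and that $f$ is at most two-to-one on their union. Let $T_\alpha$ be the chain formed by the discs and arcs of index $\alpha$.

The set $T_\alpha$ is contractible, so the line field $\ker df$ has a non-vanishing section $\xi$ near it. Near each point of $T_\alpha$ there is a smooth function $\eta$ that vanishes on $T_\alpha$ and satisfies $d\eta(\xi)>0$. Patching these by a partition of unity gives a function with the same two properties along all of $T_\alpha$. Near $T_\alpha$, its zero set is a hypersurface $H_\alpha\supseteq T_\alpha$ on which $f$ is a local diffeomorphism. We take the $H_\alpha$ disjoint and contained in the $X'_\alpha$.

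Choose a continuous function $T_\alpha\to(0,1)$ that is constant on each disc and increases strictly along the arcs, in the order of the chain. It separates any two distinct points of $T_\alpha$ with the same image under $f$. These pairs of points form a compact set, by local injectivity. So a close smooth approximation $\theta_\alpha:H_\alpha\to(0,1)$ separates them too. Then $(f,\theta_\alpha)$ is an immersion that is injective on $T_\alpha$, hence an embedding near $T_\alpha$.

Let $E_\alpha$ be a thin smooth regular neighborhood of $T_\alpha$ in $H_\alpha$. It is a boundary connected sum of discs, so it is a disc, and $(i)$ and $(ii)$ hold. By Proposition~\ref{discs}$(iv)$, $f$ is at most $(m+2)$-to-one on the union of all the arcs and all the $\partial D_i$. Remark~\ref{thin}, applied to $f$ on $\bigcup H_\alpha$, gives $(iii)$ when the neighborhoods are thin enough.
\end{proof}

\begin{prop}\label{sum}
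A $\mu$-tame map $f$ satisfying {\rm(H)} is homotopic to a smooth map $F$ with
$$b(F)\le6\mu m+8m+7k+14.$$
If $f$ is a fold map, so is $F$.
\end{prop}
\begin{proof}
Identify $B_\alpha$ with the unit ball of $\R^m$. Let $M_\alpha$ be a copy of the unit sphere $S^n\subseteq\R^m\times\C$, and let $p_\alpha:M_\alpha\to B_\alpha\subseteq N$ be the projection. Its fibers over $\inte B_\alpha$ are regular circles, and its fibers over $\partial B_\alpha$ are single fold points. By Proposition~\ref{strips}$(ii)$, the formula
$$e\longmapsto\Bigl(f(e),\sqrt{1-|f(e)|^2}\,\exp(\mathrm i\theta_\alpha(e))\Bigr)$$
embeds a slight enlargement of $E_\alpha$ in $M_\alpha$, transversely to the fibers of $p_\alpha$.

Parametrize this enlargement by the ball $|x|\le2$ of $\R^m$, with $E_\alpha$ corresponding to $|x|\le1$, and let $\psi(x)$ be the restriction of $f$. Flowing along the fibers for a short time and rescaling, we obtain embeddings of
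$$\Omega=\{(x,t)\in\R^m\times\R:|x|<2,\ |t|<2\}$$
into both $X$ and $M_\alpha$, under which both $f$ and $p_\alpha$ become $(x,t)\mapsto\psi(x)$. The copies of $\Omega$ in $X$ can be taken disjoint from each other and from a neighborhood of $\Sigma(f)$.

Remove the open ball $|x|^2+t^2<1$ from both copies of $\Omega$, and identify the two boundary spheres by the identity. The union of the two punctured copies is the piece of hyperboloid
$$\{(x,t,s):(x,t)\in\Omega,\ |x|^2+t^2-s^2=1\},$$
with $s\ge0$ on the side of $X$ and $s\le0$ on the side of $M_\alpha$. We give it this smooth structure. Doing so for every $\alpha$ produces a connected sum of $X$ with standard spheres. By the disc theorem \cite{Pa}, it is diffeomorphic to $X$ by a map that is the identity outside the copies of $\Omega$ in $X$.

The maps $f$ and $p_\alpha$ glue to a map $F$, which is smooth because it equals $\psi(x)$ on the hyperboloid. It differs from $f$ only inside the copies of $\Omega$, where both maps take values in $B_\alpha$. Hence $F$ is homotopic to $f$ by linear interpolation in these balls.

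The singular points of $F$ on the hyperboloid are those with $t=s=0$ and $|x|=1$. The equation $|x|^2-1=s^2-t^2$ shows that they are fold points. By Proposition~\ref{strips}$(iii)$, a fiber contains at most $m+2$ of them. It also contains at most $k$ fold points of the $p_\alpha$ and at most $m$ singular points of $f$. So the orders of its singular points add up to at most
\begin{equation}\label{S}
S=\mu m+2(m+2)+2k.
\end{equation}

It remains to count components. The fiber $F^{-1}(y)$ is obtained from the disjoint union of $f^{-1}(y)$ and the $p_\alpha^{-1}(y)$ by one operation for each point of $f^{-1}(y)\cap E_\alpha$. At a boundary point of $E_\alpha$, a point of $f^{-1}(y)$ is identified with a point of $p_\alpha^{-1}(y)$. At an interior point, an open interval is removed from each of the two, and the ends are glued in pairs. The second operation amounts to identifying two points and then splitting the resulting vertex in two. So each operation raises the number of components by at most one. The operations have disjoint supports and can be performed in any order.

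Perform first those at the points of $\bigcup\inte D_i$. By Proposition~\ref{discs}$(ii)$, each of them joins a regular circle not used before to the circle that has grown out of $p_\alpha^{-1}(y)$, and the result is again a single circle. By Proposition~\ref{discs}$(iii)$, at most $k+3\mu m+m$ components are left. At most $m+2$ operations remain, by Proposition~\ref{strips}$(iii)$. So $F^{-1}(y)$ has at most
$$A=3\mu m+2m+k+2$$
components. Corollary~\ref{criterion} and \eqref{S} give $b(F)\le A+3S$, which is the claimed bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For $k\le n$ and $\mu=\mu_n$, the bound of Proposition~\ref{sum} is at most $6\mu_nn+15n+6\le C_n$. Every map to $\R^m$ satisfies (H) with $k=1$, so $(i)$ follows from Proposition~\ref{generic}.

If $X$ is stably parallelizable, Propositions~\ref{folds} and~\ref{transv} provide a $2$-tame fold map to $\R^m$. For $\mu=2$ and $k=1$ the bound is $20m+21=20n+1$. This proves $(ii)$.

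For $(iii)$, a handle decomposition of $N$ gives finitely many smooth closed balls $B_\alpha$ whose interiors cover $N$, divided into $m+1$ families of disjoint balls. Choose slightly smaller open balls $V_\alpha$, with $\overline{V_\alpha}\subseteq\inte B_\alpha$, that still cover $N$. By Proposition~\ref{walsh}, the given map is homotopic to a continuous surjection $g$ with connected fibers. Since $g$ is a closed map, the open sets $X_\alpha=g^{-1}(V_\alpha)$ are connected. By Proposition~\ref{generic}, there is a $\mu_n$-tame map $f$ uniformly close to $g$. It is homotopic to $g$ and satisfies (H) with $k=n$, so Proposition~\ref{sum} applies.
\end{proof}

\begin{cor}\label{graphs}
For each $n\ge3$ there is a finite list of graphs, of total Betti number at most $3C_n$, with the following property. Every closed connected $n$-manifold has a non-empty open set of maps to $\R^{n-1}$ in which all fibers of a generic map are homeomorphic to graphs of the list.
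\end{cor}
\begin{proof}
Take a $\mu_n$-tame map close to the map $F$ of Theorem~\ref{main}$(i)$. By Proposition~\ref{nearby}$(i)$, each of its fibers is the union of at most $C_n$ circles and a graph with at most $m$ vertices and at most $m\mu_n$ edges. Its first Betti number is at most $C_n+m\mu_n\le2C_n$.
\end{proof}

\begin{rem}
Some condition on fundamental groups is needed in Theorem~\ref{main}$(iii)$. Let $\widetilde N\to N$ be a connected $d$-sheeted covering, and compose it with the projection $\widetilde N\times S^1\to\widetilde N$. Every homotopic map lifts to $\widetilde N$, and the lift is onto because its restriction to $\widetilde N\times\{1\}$ has odd degree. So all its fibers have at least $d$ components.
\end{rem}

\section{The number of components must grow with the dimension}\label{growth}
The large factor in $C_n$ comes entirely from singular points. We now show that some manifolds have singular points that force such a factor.

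\begin{thm}\label{lower}
For all large $n$ there is an $n$-manifold $X$, the product of a real projective space and a sphere, such that every map in an open dense subset of $C^\infty(X,\R^{n-1})$ has a fiber with at least $\exp(\sqrt n/512-O(1))$ components. Consequently,
$$\frac1{512}\le\liminf_{n\to\infty}\frac{\log c(n)}{\sqrt n}\le\limsup_{n\to\infty}\frac{\log c(n)}{\sqrt n}\le\log6.$$
\end{thm}

We have no control over the quadratic part of a map at a singular point. We therefore need a statement about almost every quadratic system. Its proof begins with the minimal vector normalization of Kempf and Ness \cite{KN}.

\begin{lem}\label{quadratic}
For all large $r$, the following holds. If $Q:\R^r\to\R^r$ is a homogeneous quadratic map with non-zero resultant, there are a linear map $L$ and a vector $c$ such that $Q(v)+Lv=c$ has at least $e^{r/256}/5$ non-degenerate real solutions.
\end{lem}
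\begin{proof}
The conclusion is an open condition on $Q$, and is invariant under linear changes of coordinates in source and target. So it suffices to prove it for one map in the closure of the orbit of $Q$ under $SL_r(\R)\times SL_r(\R)$. The resultant is constant on this closure, which therefore does not contain $0$.

Write the components of $Q$ as $v^TQ_iv$, with $Q_i$ symmetric, and choose a point of the closure that minimizes $\sum_i\tr Q_i^2$. The first variations in target and source show that the matrices $(\tr Q_iQ_j)_{i,j}$ and $\sum_iQ_i^2$ are scalar. After rescaling, we may thus assume
\begin{equation}\label{normal}
\tr Q_iQ_j=r\delta_{ij},\qquad\sum_iQ_i^2=rI.
\end{equation}
In particular $\sum_i(\tr Q_i)^2\le r^2$, by Bessel's inequality applied to the identity matrix.

Let $\omega$ be uniformly distributed on the unit sphere, and set $A=dQ_\omega$, so that $(AA^T)_{ij}=4\omega^TQ_iQ_j\omega$. For any matrix $B$,
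$$\E(\omega^TB\omega)^2=\frac{(\tr B)^2+\tr B^2+\tr BB^T}{r(r+2)}\le\frac{(\tr B)^2+2\tr BB^T}{r(r+2)}.$$
We apply this to $B=Q_i$ and to $B=Q_iQ_j$, and sum. By \eqref{normal}, both $\sum_{i,j}(\tr Q_iQ_j)^2$ and $\sum_{i,j}\tr(Q_iQ_j^2Q_i)$ equal $r^3$. Hence
\begin{equation}\label{moments}
\E|Q(\omega)|^2\le\frac{3r}{r+2},\qquad\tr AA^T=4r,\qquad\E\tr\bigl((AA^T)^2\bigr)\le48r.
\end{equation}

Now use Proposition~\ref{kacrice} with $P=Q/\sqrt{96r}$. The vectors $\partial_j\varphi$ have first coordinate zero, so $\varphi$ is at distance at least $1$ from their span. Thus $\gamma\ge\det(I+dP\,dP^T)$. The expected number of solutions is therefore at least the mean value of
$$\Phi(v)=\det(I+dP_v\,dP_v^T)^{1/2}\Bigl(1+\frac{|P(v)|^2}{1+|v|^2}\Bigr)^{-(r+1)/2}$$
for the probability density $\sigma_r^{-1}(1+|v|^2)^{-(r+1)/2}$.

Write $v=\rho\omega$ and $t=\rho^2/(96r)$. Then $dP_v=\sqrt t\,A$ and $|P(v)|^2/(1+|v|^2)\le t|Q(\omega)|^2$. Since $x-x^2/2\le\log(1+x)\le x$ for $x\ge0$, the estimates \eqref{moments} give
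$$\E_\omega\log\Phi(\rho\omega)\ge\tfrac12(4rt-24rt^2)-\tfrac32rt=r\bigl(\tfrac t2-12t^2\bigr).$$
The right-hand side is at least $r/256$ when $1/96\le t\le1/32$, that is, when $r\le\rho^2\le3r$. For these $\rho$, Jensen's inequality yields $\E_\omega\Phi(\rho\omega)\ge e^{r/256}$.

The density above is that of $\zeta/\zeta_0$, where $\zeta\in\R^r$ and $\zeta_0\in\R$ are independent standard Gaussians. As $r\to\infty$, the probability that $r\le\rho^2\le3r$ tends to the probability that $1/3\le\zeta_0^2\le1$, which exceeds $0.24$. So for large $r$ the expected number of solutions exceeds $e^{r/256}/5$.

Almost surely the last $r\times r$ block of $M$ is invertible, so the system is equivalent to one of the form $Q(v)+Lv=c$. By Sard's theorem, almost surely all its solutions are non-degenerate. Some realization therefore has the required property.
\end{proof}

\begin{prop}\label{ovals}
Let $r$ be as in Lemma~\ref{quadratic}, and let $f:X\to\R^m$ have corank at least $2r+2$ at some point $x$. Then there are maps arbitrarily close to $f$ with a fiber containing at least $e^{r/256}/5$ regular circles.
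\end{prop}
\begin{proof}
We may assume $f(x)=0$. Choose a subspace $K\subseteq\ker df_x$ of dimension $2r+3$, with an inner product. For each linear form $\lambda$ with $\lambda\circ df_x=0$, the Hessian of $\lambda\circ f$ at $x$ restricts to a quadratic form on $K$. Its middle eigenvalue is a continuous odd function of $\lambda$, so it vanishes for some $\lambda_0\ne0$. This form has at most $r+1$ positive and at most $r+1$ negative eigenvalues. Hence it vanishes identically on a subspace $K_0\subseteq K$ of dimension $r+2$.

Choose linear coordinates in the target so that $f=(f',f_0,f'')$, where $f_0=\lambda_0\circ f$, and $f''$ takes values in $\R^r$ and has $df''_x=0$. Choose coordinates $(u,w,v)\in\R^{m-r-1}\times\R^2\times\R^r$ centered at $x$, with $K_0=\{u=0\}$. Each perturbation below is a polynomial times a fixed cut-off function equal to $1$ near $x$.

By adding a small multiple of $u$ to $f'$, we make $\partial f'/\partial u$ invertible at $x$. Then $\{f'=0\}$ is locally a graph $u=O(|(w,v)|^2)$. On this graph
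$$f_0=O(|(w,v)|^3),\qquad f''=\widetilde Q(w,v)+O(|(w,v)|^3),$$
with $\widetilde Q$ homogeneous quadratic. By adding to $f''$ a small quadratic map in $v$, we arrange that $Q=\widetilde Q(0,\cdot)$ has non-zero resultant. Take $L$ and $c$ from Lemma~\ref{quadratic}. For small $\kappa>0$, the implicit function theorem turns each non-degenerate solution of $Q(v)+Lv=c$ into a separate regular circle of solutions of
\begin{equation}\label{model}
|w|^2=\kappa^2,\qquad\widetilde Q(w,v)+Lv=c.
\end{equation}

Fix a small $\delta>0$. Add $\delta(|w|^2-\tau^2\kappa^2)$ to $f_0$ and $\tau Lv-\tau^2c$ to $f''$. In the equations of the fiber over $0$, restricted to the graph, replace $(w,v)$ by $(\tau w,\tau v)$ and divide by $\tau^2$. As $\tau\to0$, they converge in $C^1$ on compact sets to \eqref{model}, with the first equation multiplied by $\delta$. Regular circles persist under $C^1$-small perturbations. So for small $\tau$ the perturbed map has the required fiber.
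\end{proof}

\begin{proof}[Proof of Theorem~\ref{lower}]
Let $r$ be the largest integer such that $R=2r+2$ satisfies $R(R+5)\le n$. Then $r=\sqrt n/2-O(1)$. Let $q$ be the power of $2$ with $2R<q\le4R$, and choose $n_0\equiv R\pmod q$ with $R(R+1)\le n_0<R(R+5)$. Set $X=\R P^{n_0}\times S^{n-n_0}$.

Let $\chi$ be the pull-back of the generator of $H^1(\R P^{n_0};\mathbb Z/2)$. The total Stiefel--Whitney class of $X$ is $(1+\chi)^{n_0+1}$, which agrees with $(1+\chi)^{R+1}$ in degrees less than $q$. So the matrix $(w_{R+1+j-i})_{1\le i,j\le R}$ is triangular with diagonal entries $\chi^{R+1}$, and its determinant is $\chi^{R(R+1)}\ne0$. By Proposition~\ref{porteous}, every smooth map $X\to\R^m$ has a point of corank at least $R$.

By Proposition~\ref{ovals}, the maps having a fiber with at least $e^{r/256}/5$ regular circles are dense. They form an open set because regular circles persist. This proves the first statement and the lower estimate for $c(n)$. The upper estimate is Theorem~\ref{main}$(i)$.
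\end{proof}

\section{Discussion}\label{discussion}
We have shown that one-dimensional fibers can always be given a topology bounded in terms of the dimension, and that $\log c(n)$ has order $\sqrt n$. By Proposition~\ref{sum}, the obstruction is essentially local. Once the orders of the singular points are bounded by $\mu$, the global topology of the manifold costs only a factor linear in $n$. The construction gives no control on the lengths of the fibers or on the number of fold crossings, which is consistent with the lower bounds of \cite{CT,Gr1,Gr2}.

The constants $1/512$ and $\log6$ have not been optimized, and we do not know whether $\log c(n)/\sqrt n$ converges. The exact value of $c(4)$ would also be of interest, since generic maps from $4$-manifolds to $\R^3$ have only three kinds of singular points.

For stably parallelizable manifolds, characteristic classes force no degenerate singular points. Our linear bound then comes from $m$ hypersurfaces meeting at a point of $\R^m$. We leave open whether it can be replaced by a constant independent of the dimension.

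\end{document}
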